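\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,cite}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{construction}{Construction}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Explicit Simple $t$-Designs over Finite Fields and in Polar Spaces for Every $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $t$-design over $\F_q$ is a set of $k$-dimensional subspaces of $\F_q^n$ that contains every $t$-dimensional subspace in the same number of its members. Fazeli, Lovett, and Vardy proved by a probabilistic argument that nontrivial designs without repeated blocks exist for all $t$, and they left open the problem of constructing them. This paper solves that problem. For every $q$ and $t$, we give an explicit nontrivial simple $t$-design whenever $3t\le k\le n-3t$, and also whenever $k\ge 2t+1$ and $n\ge(t+1)k$. The design has fewer than $q^{2tn}$ blocks. For fixed $q$, one can test membership and produce the block with a given index in time polynomial in $n$. Each block is the graph of a linear map together with at most $t$ marker vectors. An inner syndrome splits the linear maps into balanced classes, and an outer system of $t+1$ moment equations prescribes how many classes to keep. The same method gives explicit $t$-designs in every finite classical polar space for all block dimensions $k\ge 8t+4$. This includes designs of generators, which the known existence theorem does not reach.
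\end{abstract}

\section{Introduction}

Subspaces of a vector space over a finite field serve as codewords in random network coding~\cite{kk}, and this application has renewed interest in the $q$-analogs of combinatorial designs introduced by Cameron~\cite{cameron} and Delsarte~\cite{delsarte76}. A $t$-$(n,k,\lambda)_q$ design is a collection of $k$-dimensional subspaces of $\F_q^n$, called blocks, such that each $t$-dimensional subspace lies in exactly $\lambda$ blocks. It is \emph{simple} if no block is repeated, and \emph{nontrivial} if it is nonempty and omits some $k$-dimensional subspace.

Two standard tools for building designs on sets are of little help here. A subspace has no complement of disjoint support, which obstructs the usual recursions, and a linear group that is transitive on the $t$-dimensional subspaces for large $t$ is already transitive on the $k$-dimensional ones. Rank-metric codes come close. They cover the subspaces that avoid a fixed subspace $W$ perfectly, but they miss every subspace that meets $W$. This paper shows that the omission can be repaired exactly by allowing each block to contain at most $t$ independent vectors of $W$.

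\subsection{Related Work and Problem Formulation}

Thomas~\cite{thomas} found the first nontrivial simple $2$-designs, and Suzuki~\cite{suzuki92} extended them to all $q$. Computer searches produced the first $3$-design~\cite{bkl} and the first $q$-Steiner system with $t=2$~\cite{beovw}; see the survey~\cite{survey}. Designs of every strength with repeated blocks were obtained by Ray-Chaudhuri and Singhi~\cite{rcs}. Using the method of Kuperberg, Lovett, and Peled~\cite{klp}, Fazeli, Lovett, and Vardy~\cite{flv} proved that nontrivial simple designs exist for $k>12(t+1)$ and $n\ge ckt$, where $c$ is a large constant. Their proof exhibits no design, and they posed the problem of constructing one efficiently for large $t$. Keevash, Sah, and Sawhney~\cite{kss} later proved existence for all admissible parameters when $k$ is fixed and $n$ is large, again by a probabilistic argument. To our knowledge, no explicit nontrivial simple design with $t\ge4$ has been given.

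Less is known in polar spaces, where blocks are totally isotropic subspaces. Apart from the two classes of generators of a hyperbolic quadric, the explicit examples known to us have $t\le2$~\cite{ksw}. Wei\ss~\cite{weiss} proved nonconstructively that $t$-designs exist for $k>21t/2$ when the rank is sufficiently large in terms of $k$ and $t$. That theorem does not cover generators, for which $k$ equals the rank.

Our approach resembles the two-stage architecture that Wu, Bui, Niu, Vu, and Wang~\cite{wu} developed for permutation codes correcting deletions. They keep the message in systematic form and control it by an algebraic inner syndrome. They then adjoin $O(t)$ markers, governed by $t$ integer moments through an invertible linear system. Here the systematic part is the graph of a linear map, the markers are vectors of $W$, and the moments are those of the number of markers. Their residual graph coloring has no counterpart below, because our syndrome classes are exactly balanced.

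The ingredients of the inner stage are classical. The syndrome classes are cosets of the rank-metric codes of Delsarte~\cite{delsarte78} and Gabidulin~\cite{gabidulin}, lifted to subspaces as in~\cite{skk}. Etzion and Silberstein~\cite{es} showed that such lifts are transversal designs. Decompositions of the Grassmannian by intersection with a fixed subspace were used to build designs recursively in~\cite{bkkl}, and analogous codes of symmetric forms appear in~\cite{schmidt}. The new step is the outer stage. We show that the moment equations have a solution that is positive, suitably divisible, and small enough to be realized without repeating a block.

\subsection{Main Contributions}

The following results hold for every prime power $q$ and every $t\ge1$.
\begin{enumerate}[leftmargin=*,label=\arabic*)]
\item We construct an explicit nontrivial simple $t$-design in $\F_q^n$ whenever $t<k\le n/2$ and $(k-2t)(n-k)\ge tk-\binom t2$ (Theorem~\ref{thm:proj}). With duality, this covers all $k$ with $3t\le k\le n-3t$. For instance, it gives a $4$-$(24,12,\lambda)_q$ design for every $q$.
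\item We construct an explicit nontrivial simple $t$-design in every finite classical polar space of rank $d$, for every $k$ with $8t+4\le k\le d$ (Theorem~\ref{thm:polar}).
\item We extend the first construction to pairwise disjoint designs that together contain more than one eighth of all $k$-dimensional subspaces (Corollary~\ref{cor:disjoint}).
\end{enumerate}

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes the geometries and the notation. Section~\ref{sec:proj} develops both stages and treats projective spaces, and Section~\ref{sec:polar} treats polar spaces. Section~\ref{sec:ext} contains the extensions. Section~\ref{sec:comp} compares the results with the existence theorems, and Section~\ref{sec:concl} lists what remains open.

\section{Notation and Preliminaries}\label{sec:prelim}

Let $q$ be a power of the prime $p$. The Gaussian coefficient
\[
\gb ma\triangleq\prod_{i=0}^{a-1}\frac{q^{m-i}-1}{q^{a-i}-1}
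\]
counts the $a$-dimensional subspaces of $\F_q^m$ and vanishes for $a>m$. We use the standard facts
\begin{equation}\label{eq:gauss}
\gb mj\gb ja=\gb ma\gb{m-a}{j-a},\qquad
\sum_{i=0}^m(-1)^iq^{\binom i2}\gb mi=\mathbf 1\{m=0\},\qquad
q^{a(m-a)}\le\gb ma<4q^{a(m-a)}.
\end{equation}
The inner stages rest on interpolation by linearized polynomials.

\begin{lemma}[Linearized Interpolation]\label{lem:interp}
Let $x_1,\dots,x_b\in\F_{q^m}$ be linearly independent over $\F_q$, and let $s\ge b$. The linear map
\[
\F_{q^m}^s\to\F_{q^m}^b,\qquad (c_0,\dots,c_{s-1})\mapsto\Bigl(\sum_{i<s}c_ix_l^{q^i}\Bigr)_{l=1}^b,
\]
is surjective. It is bijective when $s=b$.
\end{lemma}

\begin{proof}
It suffices to show injectivity for $s=b$. A vector in the kernel gives a polynomial of degree at most $q^{b-1}$ that vanishes on the $q^b$ elements spanned by the $x_l$. This polynomial is zero.
\end{proof}

\subsection{The Projective and Polar Geometries}

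We treat two geometries together. Each has a family of subspaces called \emph{flats} and a distinguished flat $W$ of dimension $w$. An $i$-flat is a flat of dimension $i$. Throughout, $t<k\le w$.

In the \emph{projective} geometry, $V=H\oplus W$ with $H=\F_q^k$, $W=\F_q^w$, and $n=k+w$. Every subspace is a flat.

In the \emph{polar} geometry of rank $d$, we have $V=H\oplus V_0\oplus W$ with $H=W=\F_q^d$ and $V_0=\F_q^\kappa$, so $w=d$. Vectors are written $(x,v,y)$. In the Hermitian case $q$ is a square and a bar denotes the entrywise map $c\mapsto c^{\sqrt q}$. In the other cases the bar is the identity. Put $\langle x,y\rangle\triangleq\bar x^Ty$ and $Y^*\triangleq\bar Y^T$. Every finite classical polar space has one of the following forms, where $Q_0$ is an anisotropic quadratic form.
\begin{center}
\begin{tabular}{llcc}
\toprule
Type & Form & $\kappa$ & $\varepsilon$\\
\midrule
Symplectic & $\langle x,y'\rangle-\langle y,x'\rangle$ & $0$ & $1$\\
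Hermitian & $\langle x,y'\rangle+\langle y,x'\rangle+\langle v,v'\rangle$ & $0,1$ & $1/2$\\
Quadric & $\langle x,y\rangle+Q_0(v)$ & $0,1,2$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
The flats are the subspaces on which the form vanishes identically, and the $d$-flats are called \emph{generators}. Set $e\triangleq\varepsilon+\kappa$. We use three standard facts~\cite[Sec.~9.4]{bcn}. There are $\gb d1(q^{d-1+e}+1)$ flats of dimension one. The isometry group is transitive on generators. For an $i$-flat $U$, the quotient $U^\perp/U$ is a polar space of the same type and of rank $d-i$.

In both geometries, an $i$-flat lies in exactly $\theta_i/(q-1)$ flats of dimension $i+1$, where
\[
\theta_i\triangleq
\begin{cases}
q^{n-i}-1&\text{(projective)},\\
(q^{d-i}-1)(q^{d-i-1+e}+1)&\text{(polar)}.
\end{cases}
\]
Counting chains shows that an $i$-flat lies in exactly
\begin{equation}\label{eq:ui}
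u_i\triangleq\prod_{l=i}^{t-1}\theta_l\Big/\prod_{l=1}^{t-i}(q^l-1)
\end{equation}
flats of dimension $t$.

Let $\pi\colon V\to H$ be the coordinate projection. The \emph{marker count} of a flat $B$ is $a(B)\triangleq\dim(B\cap W)$. The \emph{stratum} $\cS_a$ is the set of $k$-flats with marker count $a$.

\begin{lemma}[Invariance of Stratum Counts]\label{lem:type}
The number $\nu_a(U)$ of members of $\cS_a$ that contain a $t$-flat $U$ depends on $U$ only through $a(U)$.
\end{lemma}

\begin{proof}
Let $j=a(U)$. In the projective case, put $W_U=(W+U)/U$, a subspace of dimension $w-j$ in $V/U$. In the polar case, put $W_U=((W\cap U^\perp)+U)/U$. Since $W$ is a maximal flat, $U\cap W^\perp=U\cap W$. Hence $W\cap U^\perp$ has dimension $d-(t-j)$, and $W_U$ is a generator of $U^\perp/U$.

For a $k$-flat $B\supseteq U$, the modular law gives $(B/U)\cap W_U=((B\cap W)+U)/U$, which has dimension $a(B)-j$. So $\nu_a(U)$ counts the $(k-t)$-flats of the quotient that meet $W_U$ in dimension $a-j$. Up to isomorphism, the quotient together with $W_U$ depends only on $j$.
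\end{proof}

\subsection{Designs and Balanced Partitions}

\begin{definition}[Explicit Design]
A \emph{simple $t$-design of index $\lambda$} is a set $\cD$ of $k$-flats such that every $t$-flat lies in exactly $\lambda$ members of $\cD$. It is \emph{nontrivial} if it is nonempty and omits some $k$-flat. A family of designs is \emph{explicit} if, for fixed $q$, deterministic algorithms running in time polynomial in $\dim V$ decide whether a given subspace is a block, and compute a fixed bijection from $\{0,\dots,|\cD|-1\}$ to $\cD$.
\end{definition}

\begin{definition}[Balanced Partition]
A partition of a set of $k$-flats into classes is \emph{balanced} if the classes have equal size and, for each $t$-flat $U$, all classes have the same number of members containing $U$.
\end{definition}

For fixed $q$, the extension fields we need can be constructed deterministically in polynomial time~\cite{shoup}. Subspaces of a given dimension can be ranked and unranked in polynomial time~\cite{se}.

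\section{Designs in Projective Spaces}\label{sec:proj}

The construction has two stages. The inner stage divides each stratum into cells and gives each cell a balanced partition. Keeping the same fraction of every cell of a stratum then makes the coverage of a $t$-flat depend only on its marker count. The outer stage chooses the fractions for $\cS_0,\dots,\cS_t$ so that the resulting $t+1$ coverages coincide.

\subsection{A Polynomial-Time Inner Syndrome}

Let $B\in\cS_a$ in the projective geometry. Put $A=B\cap W$ and $P=\pi(B)$, so that $\dim P=k-a$. There is a unique $M\in\Hom(P,W/A)$ with
\[
B=\{(x,y):x\in P,\ y+A=Mx\},
\]
and every triple $(A,P,M)$ with these dimensions occurs. A \emph{cell} consists of all $B$ with given $A$ and $P$. Thus $\cS_a$ is a union of $C_a$ cells of size $z_a$, where
\begin{equation}\label{eq:projcells}
C_a=\gb wa\gb ka,\qquad z_a=q^{(k-a)(w-a)}.
\end{equation}

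Assume $k\ge2t$ and $a\le t$. Use reduced echelon bases to identify $W/A$ with $\F_{q^{w-a}}$, and to identify $P$ with the span of the first $k-a$ elements of a fixed basis of that field. By Lemma~\ref{lem:interp}, there are unique coefficients $c_i\in\F_{q^{w-a}}$ with
\[
Mx=\sum_{i=0}^{k-a-1}c_ix^{q^i}\qquad(x\in P).
\]
The \emph{inner syndrome} $s(B)$ is the tuple $(c_t,\dots,c_{k-a-1})$, read in base $q$ as an integer in $\{0,\dots,q^{(k-a-t)(w-a)}-1\}$.

\begin{lemma}[Inner Projective Partition]\label{lem:innerproj}
The syndrome classes form a balanced partition of each cell of $\cS_a$. Each class has size $q^{t(w-a)}$.
\end{lemma}

\begin{proof}
A class is parametrized by $(c_0,\dots,c_{t-1})$, which gives its size. Let $U$ be a $t$-flat and $b=\dim\pi(U)\le t$. No member of the cell contains $U$ unless $U\cap W\subseteq A$ and $\pi(U)\subseteq P$. If both inclusions hold, then $U$ induces a linear map $\pi(U)\to W/A$, and $U\subseteq B$ exactly when $M$ extends this map. By Lemma~\ref{lem:interp}, exactly $q^{(t-b)(w-a)}$ choices of $(c_0,\dots,c_{t-1})$ achieve this, whatever the syndrome is.
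\end{proof}

\subsection{An Algebraic Outer Moment System}\label{subsec:outer}

This subsection applies to both geometries. For a positive integer $\Lambda$ and $0\le j\le t$, define
\begin{equation}\label{eq:lambdaj}
\lambda_j\triangleq\Lambda\prod_{i=0}^{j-1}(q^{k-i}-1)\prod_{i=j}^{t-1}\theta_i .
\end{equation}
By \eqref{eq:ui}, these integers satisfy
\begin{equation}\label{eq:derived}
\gb{k-i}{t-i}\lambda_i=u_i\lambda_t\qquad(0\le i\le t).
\end{equation}
The first lemma reduces the design property to $t+1$ moments of the marker count.

\begin{lemma}[Moment Criterion]\label{lem:criterion}
Let $\cD$ be a set of $k$-flats. Suppose that the number of members of $\cD$ containing a $t$-flat $U$ depends only on $a(U)$, and that
\begin{equation}\label{eq:moments}
\sum_{B\in\cD}\gb{a(B)}i=\gb wi\lambda_i\qquad(0\le i\le t).
\end{equation}
Then $\cD$ is a $t$-design of index $\lambda_t$ with $\lambda_0$ blocks.
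\end{lemma}

\begin{proof}
Let $c(U)$ be the number of members of $\cD$ containing $U$. Count the triples $(I,U,B)$ with $I\subseteq U\subseteq B$, where $I$ is an $i$-dimensional subspace of $W$, $U$ is a $t$-flat, and $B\in\cD$. By \eqref{eq:moments} and \eqref{eq:derived},
\[
\sum_Uc(U)\gb{a(U)}i=\gb{k-i}{t-i}\sum_{B\in\cD}\gb{a(B)}i=\lambda_t\gb wi u_i=\lambda_t\sum_U\gb{a(U)}i .
\]
Put $x_j=\sum_{U:\,a(U)=j}(c(U)-\lambda_t)$. Then $\sum_{j=i}^t\gb ji x_j=0$ for $0\le i\le t$. This system is unitriangular, so every $x_j$ is zero. All terms of the sum defining $x_j$ are equal, and hence $c(U)=\lambda_t$ for every $U$. The case $i=0$ of \eqref{eq:moments} gives the number of blocks.
\end{proof}

We now solve \eqref{eq:moments} using marker counts at most $t$. The number of blocks to be taken from $\cS_a$ is the truncated inclusion--exclusion sum
\begin{equation}\label{eq:Na}
N_a\triangleq\sum_{j=a}^t(-1)^{j-a}q^{\binom{j-a}2}\gb ja\gb wj\lambda_j
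=\gb wa\sum_{j=a}^t(-1)^{j-a}q^{\binom{j-a}2}\gb{w-a}{j-a}\lambda_j .
\end{equation}

\begin{lemma}[Positive Integral Solution]\label{lem:solution}
The integers $N_0,\dots,N_t$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\sum_{a=0}^tN_a\gb ai=\gb wi\lambda_i$ for $0\le i\le t$.
\item $N_a$ is divisible by $\Lambda\gb wa\gb ka$.
\item We have $0<N_a\le\gb wa\lambda_a$, provided that
\begin{equation}\label{eq:pos}
(q^{w-j}-1)(q^{k-j}-1)<(q-1)\theta_j\qquad(0\le j<t).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficient of $\gb wj\lambda_j$ on the left is zero for $j<i$. For $j\ge i$, by \eqref{eq:gauss}, it is
\[
\sum_{a=i}^j(-1)^{j-a}q^{\binom{j-a}2}\gb ja\gb ai
=\gb ji\sum_{m=0}^{j-i}(-1)^mq^{\binom m2}\gb{j-i}m=\mathbf 1\{j=i\}.
\]

(ii) For $j\ge a$, the integer $\lambda_j/\Lambda$ is a multiple of $\prod_{i<a}(q^{k-i}-1)$, and therefore of $\gb ka$. Apply this to the second expression in \eqref{eq:Na}.

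(iii) In that expression, the ratio of the absolute values of the terms $j+1$ and $j$ is
\[
\frac{q^{j-a}}{q^{j+1-a}-1}\cdot\frac{(q^{w-j}-1)(q^{k-j}-1)}{\theta_j}.
\]
The first factor is at most $1/(q-1)$, and the second is less than $q-1$. The sum is therefore alternating with strictly decreasing terms. It is positive and is at most its first term.
\end{proof}

The next theorem combines the two stages.

\begin{theorem}[From Balanced Partitions to Designs]\label{thm:outer}
Assume \eqref{eq:pos}, and write $T_a=|\cS_a|$. Let $\gamma$ and $D$ be positive integers such that the following hold for $0\le a\le t$.
\begin{enumerate}[label=(\alph*)]
\item $\cS_a$ is a disjoint union of $C_a$ cells of equal size $z_a$, and $C_a$ divides $D\gb wa\gb ka$.
\item Each cell has a balanced partition whose class size divides $\gamma$.
\item $\gb wa\lambda_a/\lambda_0\le T_a/T_0$.
\end{enumerate}
Take $\Lambda=\gamma D$ and suppose that $L\triangleq\lfloor T_0/\lambda_0\rfloor\ge1$. Then $m_a\triangleq N_a/C_a$ is a positive multiple of $\gamma$, and $Lm_a\le z_a$. Any set formed by taking a union of classes of total size $m_a$ from each cell of $\cS_a$, for every $a\le t$, is a nontrivial simple $t$-design of index $\lambda_t$ with $\lambda_0$ blocks.
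\end{theorem}

\begin{proof}
By Lemma~\ref{lem:solution} and (a), $m_a$ is a positive multiple of $\gamma$. By Lemma~\ref{lem:solution}(iii) and (c),
\[
LN_a\le L\gb wa\lambda_a\le \frac{L\lambda_0}{T_0}\,T_a\le C_az_a .
\]
So $Lm_a\le z_a$, and by (b) each cell contains a union of classes of size exactly $m_a$.

Let $\cD$ be the resulting set and let $U$ be a $t$-flat. The partitions are balanced, so $\cD$ contains exactly the fraction $m_a/z_a$ of those members of each cell of $\cS_a$ that contain $U$. Thus $U$ lies in $\sum_{a\le t}(m_a/z_a)\nu_a(U)$ members of $\cD$. By Lemma~\ref{lem:type}, this number depends only on $a(U)$. Moreover, $\cD$ has $N_a$ members in $\cS_a$ for $a\le t$ and no others, so \eqref{eq:moments} holds by Lemma~\ref{lem:solution}(i). Lemma~\ref{lem:criterion} now shows that $\cD$ is a design with the stated parameters. It omits the $k$-dimensional subspaces of $W$, whose marker count is $k>t$.
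\end{proof}

\subsection{The Full Projective Construction}

Return to the projective geometry, and take $\gamma=q^{tw}$ and $D=1$. By \eqref{eq:projcells} and \eqref{eq:Na}, the number $m_a/q^{t(w-a)}$ of syndrome classes to keep in each cell of $\cS_a$ is
\begin{equation}\label{eq:sigma}
\sigma_a\triangleq q^{ta}\prod_{i=1}^a(q^i-1)\sum_{j=a}^t(-1)^{j-a}q^{\binom{j-a}2}\gb{w-a}{j-a}\prod_{i=a}^{j-1}(q^{k-i}-1)\prod_{i=j}^{t-1}(q^{n-i}-1).
\end{equation}

\begin{construction}[Projective Design]\label{con:proj}
Whether a $k$-dimensional subspace $B$ of $\F_q^n$ is a block is decided as follows.
\begin{enumerate}[label=\arabic*)]
\item Compute $a=\dim(B\cap W)$, and reject $B$ if $a>t$.
\item Compute the inner syndrome $s(B)$.
\item Accept $B$ if and only if $s(B)<\sigma_a$.
\end{enumerate}
\end{construction}

\begin{theorem}[Explicit $t$-Designs over $\F_q$]\label{thm:proj}
Let $q$ be a prime power, let $1\le t<k\le n/2$, and suppose that
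\begin{equation}\label{eq:projcond}
(k-2t)(n-k)\ge tk-\binom t2 .
\end{equation}
Then Construction~\ref{con:proj} defines an explicit nontrivial simple $t$-$(n,k,\lambda)_q$ design $\cD$ with
\[
\lambda=q^{t(n-k)}\prod_{i=0}^{t-1}(q^{k-i}-1),\qquad
|\cD|=q^{t(n-k)}\prod_{i=0}^{t-1}(q^{n-i}-1)<q^{2tn}.
\]
Condition \eqref{eq:projcond} holds if $k\ge3t$. It also holds if $k\ge2t+1$ and $n\ge(t+1)k$.
\end{theorem}

\begin{proof}
The right side of \eqref{eq:projcond} is positive, so $k>2t$ and the inner syndrome is defined. We verify the hypotheses of Theorem~\ref{thm:outer} with $w=n-k$.

Condition \eqref{eq:pos} holds because $(q^{w-j}-1)(q^{k-j}-1)<q^{n-2j}-1\le\theta_j$. Conditions (a) and (b) follow from \eqref{eq:projcells} and Lemma~\ref{lem:innerproj}. For (c), we have $\lambda_a/\lambda_0=\gb ka/\gb na$, and hence
\[
\gb wa\frac{\lambda_a}{\lambda_0}\le\gb wa\gb ka q^{-a(n-a)}=\frac{T_a}{T_0}.
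\]
Finally, \eqref{eq:projcond} is equivalent to $t(n+w)-\binom t2\le kw$, which gives
\[
\lambda_0=q^{tw}\prod_{i<t}(q^{n-i}-1)<q^{t(n+w)-\binom t2}\le q^{kw}=T_0 .
\]
Theorem~\ref{thm:outer} yields the design and its parameters.

The integers $\sigma_a$ have $O(n^2\log q)$ bits and are computed from \eqref{eq:sigma}. The membership test consists of Gaussian elimination and one linear system over $\F_{q^{w-a}}$. To index the blocks, order them lexicographically by $a$, the ranks of $A$ and $P$, the syndrome, and $(c_0,\dots,c_{t-1})$. For each $a$, the remaining entries range independently over sets of known size, so an index is decoded by integer division.

If $k\ge3t$, then $(k-2t)(n-k)\ge tk$ because $n-k\ge k$. If $k\ge2t+1$ and $n\ge(t+1)k$, then $(k-2t)(n-k)\ge n-k\ge tk$.
\end{proof}

\begin{example}
Let $q=2$, $t=2$, and $k=w=6$. Then \eqref{eq:sigma} gives $(\sigma_0,\sigma_1,\sigma_2)=(2800728,\,4344,\,48)$, out of $2^{24}$, $2^{15}$, and $2^8$ available classes. A $t$-flat with marker count $j$ lies in $\gb{w-j}{a-j}\gb{k-t+j}a$ compatible cells of $\cS_a$, and in $q^{j(w-a)}$ members of each class of such a cell. For $j=0,1,2$, the resulting coverages are
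\begin{align*}
2800728+4344\cdot63\cdot15+48\cdot651\cdot35&=7999488,\\
4344\cdot32\cdot31+48\cdot16\cdot31\cdot155&=7999488,\\
48\cdot256\cdot651&=7999488 .
\end{align*}
All three equal $\lambda=2^{12}\cdot63\cdot31$, as the theorem asserts.
\end{example}

\begin{example}
The parameters $t=4$, $k=12$, and $n=24$ satisfy \eqref{eq:projcond}. For every $q$, we obtain a nontrivial simple $4$-$(24,12,\lambda)_q$ design with $\lambda=q^{48}(q^{12}-1)(q^{11}-1)(q^{10}-1)(q^9-1)$.
\end{example}

\section{Designs in Polar Spaces}\label{sec:polar}

The outer system of Section~\ref{subsec:outer} carries over unchanged. The inner stage must be rebuilt, because the linear map describing a flat is now constrained by the form.

\subsection{A Polynomial-Time Inner Partition}

Call a form \emph{admissible} if it is symmetric in the symplectic case, skew-Hermitian in the Hermitian case, and alternating in the quadric case. Let $\cZ$ be the additive group of $d\times d$ matrices $Y$ for which $\langle x,Yx'\rangle$ is admissible. It acts on $V$ by the isometries
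\[
(x,v,y)\mapsto(x,v,y+Yx).
\]

Let $B\in\cS_a$, and put $A=B\cap W$, $P=\pi(B)$, and $b=k-a$. Since the form is anisotropic on $V_0$, a vector $(0,v,y)\in B$ has $v=0$. Hence $\dim P=b$, and there are unique maps $X\in\Hom(P,V_0)$ and $M\in\Hom(P,W/A)$ with
\begin{equation}\label{eq:polarB}
B=\{(x,Xx,y):x\in P,\ y+A=Mx\}.
\end{equation}
A \emph{cell} consists of all $k$-flats with given $A$, $P$, and $X$.

\begin{lemma}[Polar Cells]\label{lem:cells}
The stratum $\cS_a$ consists of $C_a$ cells of size $z_a$, where
\[
C_a=\gb dk\gb ka q^{\kappa b},\qquad z_a=q^{b(d-k+\varepsilon)+\binom b2}.
\]
Each cell is an orbit of $\cZ$.
\end{lemma}

\begin{proof}
The subspace \eqref{eq:polarB} is a flat exactly when $\langle P,A\rangle=0$ and the form $f_M(x,x')\triangleq\langle x,Mx'\rangle$ on $P$, which is then well defined, satisfies
\begin{align*}
f_M(x,x')-f_M(x',x)&=0&&\text{(symplectic)},\\
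f_M(x,x')+\overline{f_M(x',x)}&=-\langle Xx,Xx'\rangle&&\text{(Hermitian)},\\
f_M(x,x)&=-Q_0(Xx)&&\text{(quadric)}.
\end{align*}
In the matrix of such a form, the entries above the diagonal are free and determine those below it. Each diagonal entry has $q$, $\sqrt q$, or $1$ possible values, respectively. So for every $X$ there are $q^{\binom b2+\varepsilon b}$ such forms. The map $M\mapsto f_M$ is onto the space of sesquilinear forms on $P$. Its kernel is $\Hom(P,P^\circ/A)$, where $P^\circ=\{y:\langle P,y\rangle=0\}$, and has size $q^{b(d-k)}$. This gives $z_a$. There are $\gb da\gb{d-a}{b}=\gb dk\gb ka$ pairs $(A,P)$ and $q^{\kappa b}$ maps $X$, which gives $C_a$.

The group $\cZ$ preserves $(A,P,X)$. Let $M$ and $M'$ describe two flats in one cell, and lift $M'-M$ to a linear map $K\colon P\to W$. The form $\langle x,Kx'\rangle$ on $H\times P$ is admissible on $P\times P$. Choose a complement $P'$ of $P$ in $H$. Extend the form to $P\times P'$ by the required symmetry and to $P'\times P'$ by zero. The matrix $Y$ of the extension lies in $\cZ$ and satisfies $Y|_P=K$. It maps the first flat to the second.
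\end{proof}

Assume $d\ge2t$ and identify $\F_q^d$ with $\F_{q^d}$. Let $\cG$ be the space of matrices of the maps $x\mapsto\sum_{i<2t}c_ix^{q^i}$. Define the subgroup $\cC\le\cZ$ by
\[
\cC\triangleq
\begin{cases}
\{G+G^T+\Delta:G\in\cG,\ \Delta\text{ diagonal}\}&\text{(symplectic)},\\
\{G-G^*:G\in\cG\}&\text{(otherwise)}.
\end{cases}
\]
Its order divides $q^{(2t+1)d}$. If $\cG$ is replaced by the space of all matrices, the same formulas give all of $\cZ$.

\begin{lemma}[Two-Sided Interpolation]\label{lem:twosided}
For every $Y\in\cZ$ and every subspace $R\subseteq H$ of dimension at most $t$, some element of $\cC$ agrees with $Y$ on $R$.
\end{lemma}

\begin{proof}
It suffices to show that, for every matrix $G_0$, there is $G\in\cG$ such that both $G-G_0$ and $(G-G_0)^*$ vanish on $R$. Let $\Phi$ be the span of the functionals $G\mapsto y^TGx$ with $x\in R$ or $y\in\bar R$. The coefficient matrix of any element of $\Phi$ is a sum of two matrices of rank at most $t$. So a nonzero element of $\Phi$ has the form $G\mapsto\sum_{i=1}^ry_i^TGx_i$, with $1\le r\le2t$, independent $x_i$, and nonzero $y_i$.

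By Lemma~\ref{lem:interp}, the vectors $Gx_1,\dots,Gx_r$ can be prescribed arbitrarily with $G\in\cG$. Hence no nonzero element of $\Phi$ vanishes on $\cG$, and the evaluation map from $\cG$ to the dual space of $\Phi$ is onto. Choose $G\in\cG$ that agrees with $G_0$ under every functional in $\Phi$. Then $(G-G_0)R=0$ and $(G-G_0)^T\bar R=0$, as required.
\end{proof}

\begin{lemma}[Inner Polar Partition]\label{lem:innerpolar}
The $\cC$-orbits form a balanced partition of each cell. The class size divides $q^{(2t+1)d}$.
\end{lemma}

\begin{proof}
The abelian group $\cZ$ is transitive on the cell, so any two $\cC$-orbits have the form $\mathcal O$ and $Y\mathcal O$ with $Y\in\cZ$. They have the same size, which divides $|\cC|$. Let $U$ be a $t$-flat. By Lemma~\ref{lem:twosided}, we can write $Y=Y_1+Y_2$, where $Y_1\in\cC$ and $Y_2$ vanishes on $\pi(U)$. The isometry defined by $Y_2$ fixes $U$ pointwise and maps $\mathcal O$ onto $Y\mathcal O$. The two orbits therefore have equally many members containing $U$.
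\end{proof}

\subsection{The Full Polar Construction}

Take $\gamma=q^{(2t+1)d}$ and $D=\gb dk q^{\kappa k}$, and let $m_a=N_a/C_a$ with $\Lambda=\gamma D$. In a fixed cell, the maps $M$ form an affine space over $\F_p$. The $\cC$-orbits are the cosets of the subspace obtained by restricting $\cC$ to $P$ and reducing modulo $A$. Gaussian elimination therefore numbers the orbits canonically as $0,1,2,\dots$, and this number serves as the inner syndrome.

\begin{construction}[Polar Design]\label{con:polar}
Whether a $k$-flat $B$ is a block is decided as follows.
\begin{enumerate}[label=\arabic*)]
\item Compute $a=\dim(B\cap W)$, and reject $B$ if $a>t$.
\item Compute the number $s$ and the size $g$ of the $\cC$-orbit of $B$ in its cell.
\item Accept $B$ if and only if $s<m_a/g$.
\end{enumerate}
\end{construction}

The hyperbolic case $e=0$ with $k=d$ needs no construction. There, each $(d-1)$-flat lies in exactly one generator from each of the two classes of generators. Either class is thus an explicit nontrivial simple $t$-design for every $t<d$. The next theorem covers the other cases.

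\begin{theorem}[Explicit $t$-Designs in Polar Spaces]\label{thm:polar}
Consider a finite classical polar space of rank $d$ over $\F_q$. Let $t\ge1$ and $k\le d$ satisfy $(e,k)\ne(0,d)$ and
\begin{equation}\label{eq:polarcond}
\tfrac12k(2d-k-1)\ge(4t+1)d+2t .
\end{equation}
Then Construction~\ref{con:polar} defines an explicit nontrivial simple $t$-design $\cD$ of $k$-flats with
\[
\lambda=q^{(2t+1)d+\kappa k}\gb dk\prod_{i=0}^{t-1}(q^{k-i}-1),\qquad
|\cD|<\gb dk q^{(4t+3)d+2t}.
\]
Condition \eqref{eq:polarcond} holds whenever $8t+4\le k\le d$. It also holds for each fixed $k\ge4t+2$ when $d$ is large.
\end{theorem}

\begin{proof}
Condition \eqref{eq:polarcond} forces $d\ge k>4t+1$, so the inner partition is defined. We again verify the hypotheses of Theorem~\ref{thm:outer}, now with $w=d$. First,
\[
\frac{(q^{d-j}-1)(q^{k-j}-1)}{\theta_j}=\frac{q^{k-j}-1}{q^{d-j-1+e}+1}<q^{k-d+1-e}.
\]
The right side is at most $1$ if $k<d$ or $e\ge1$. In the remaining case $k=d$ and $e=1/2$, it equals $\sqrt q$, which is at most $q-1$ because $q\ge4$. This proves \eqref{eq:pos}.

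Conditions (a) and (b) follow from Lemmas~\ref{lem:cells} and~\ref{lem:innerpolar}. Lemma~\ref{lem:cells} also gives
\[
T_a=\gb dk\gb ka\prod_{i=a}^{k-1}q^{d-i-1+e}.
\]
Condition (c) follows, since
\[
\gb da\frac{\lambda_a}{\lambda_0}=\gb ka\prod_{i<a}\frac1{q^{d-i-1+e}+1}\le\gb ka\prod_{i<a}\frac1{q^{d-i-1+e}}=\frac{T_a}{T_0}.
\]
Finally, $\theta_i<q^{2d+2}$, so \eqref{eq:polarcond} yields
\[
\lambda_0<D\,q^{(4t+1)d+2t}\le D\,q^{k(2d-k-1)/2+\varepsilon k}=T_0 .
\]
Theorem~\ref{thm:outer} gives the design and its index. The bound on $|\cD|=\lambda_0$ uses $\kappa k\le2d$.

The membership test is linear algebra over $\F_p$ in dimension polynomial in $d$. Each cell of $\cS_a$ holds exactly $m_a$ blocks. The blocks can therefore be indexed by $a$, the label $(A,P,X)$, the orbit number, and the coordinates within the orbit.

If $8t+4\le k\le d$, the left side of \eqref{eq:polarcond} is at least $(4t+2)(d-1)$. This is at least the right side because $d\ge6t+2$. For fixed $k\ge4t+2$, the left side is $kd-O(1)$, which exceeds the right side for large $d$.
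\end{proof}

\section{Extension to Large Blocks and Disjoint Families}\label{sec:ext}

This section concerns the projective geometry. The restriction $k\le n/2$ is removed by the known duality of designs~\cite{suzuki90}, whose short proof we include.

\begin{lemma}[Duality]\label{lem:dual}
Let $\cD$ be a simple $t$-design of $k$-dimensional subspaces of $\F_q^n$, where $t\le k\le n-t$. Then the orthogonal complements of its blocks form a simple $t$-design.
\end{lemma}

\begin{proof}
We must show that the number of blocks contained in a subspace $E$ of codimension $t$ does not depend on $E$. For $i\le t$, double counting shows that all $i$-dimensional subspaces lie in the same number of blocks. Hence $\sum_{B\in\cD}\gb{\dim(B\cap E)}i$ does not depend on $E$. Since $\gb xi$ is a polynomial of degree $i$ in $q^x$, the same is true of $\sum_Bf(q^{\dim(B\cap E)})$ for every polynomial $f$ of degree at most $t$. Take $f(\xi)=\prod_{i=1}^t(\xi-q^{k-i})$. Because $k-t\le\dim(B\cap E)\le k$, this sum is $f(q^k)\neq0$ times the number of blocks contained in $E$.
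\end{proof}

\begin{corollary}[All Intermediate Block Dimensions]\label{cor:all}
For every prime power $q$, every $t\ge1$, and all $k,n$ with $3t\le k\le n-3t$, there is an explicit nontrivial simple $t$-$(n,k,\lambda)_q$ design with fewer than $q^{2tn}$ blocks.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:proj} with block dimension $\min\{k,n-k\}$, and use Lemma~\ref{lem:dual} if $k>n/2$.
\end{proof}

The syndrome classes left unused by Construction~\ref{con:proj} give further designs.

\begin{corollary}[Disjoint Designs]\label{cor:disjoint}
Under the hypotheses of Theorem~\ref{thm:proj}, let $L=\lfloor q^{k(n-k)}/|\cD|\rfloor$. There are $L$ pairwise disjoint explicit designs with the parameters of $\cD$. Together they contain more than one eighth of all $k$-dimensional subspaces. In particular, each of $\lambda,2\lambda,\dots,L\lambda$ is the index of an explicit nontrivial simple $t$-design.
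\end{corollary}

\begin{proof}
For $0\le\ell<L$, change the last step of Construction~\ref{con:proj} to $\ell\sigma_a\le s(B)<(\ell+1)\sigma_a$. Theorem~\ref{thm:outer} gives $Lm_a\le z_a$, so these syndromes exist and each choice of $\ell$ defines a design. The designs are disjoint, and all of them omit the subspaces of $W$. By \eqref{eq:gauss}, their total size satisfies $L|\cD|>\frac12q^{k(n-k)}>\frac18\gb nk$. Unions of these designs give the stated indices.
\end{proof}

\section{Parameter and Size Comparisons}\label{sec:comp}

Table~\ref{tab:comp} places the constructions next to the existence theorems for general $t$.

\begin{table}[!ht]
\centering
\caption{Nontrivial Simple $t$-Designs for Arbitrary $t$ and $q$}\label{tab:comp}
\begin{tabular}{lllc}
\toprule
Geometry & Reference & Range & Explicit\\
\midrule
Projective & \cite{flv} & $k>12(t+1)$, $n\ge ckt$ & no\\
Projective & \cite{kss} & $k>t$ fixed, $n$ large & no\\
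Projective & Theorem~\ref{thm:proj} & $k\ge2t+1$, $n\ge(t+1)k$ & yes\\
Projective & Corollary~\ref{cor:all} & $3t\le k\le n-3t$ & yes\\
\midrule
Polar & \cite{weiss} & $k>21t/2$, $d$ large in terms of $k$ and $t$ & no\\
Polar & Theorem~\ref{thm:polar} & $8t+4\le k\le d$ & yes\\
\bottomrule
\end{tabular}
\end{table}

In the projective case, the range of Corollary~\ref{cor:all} contains block dimensions such as $k=\lfloor n/2\rfloor$, which neither existence theorem covers. The size bound $q^{2tn}$ also improves the bound $q^{12(t+1)n}$ of~\cite{flv}. Every $t$-design has at least $\gb nt/\gb kt\ge q^{t(n-k)}$ blocks, and for $k\le n/2$ our designs have at most the cube of this number. For fixed $k$ and large $n$, the theorem of~\cite{kss} gives much smaller designs and also covers $t<k\le2t$.

In the polar case, our designs of generators have $q^{O(td)}$ blocks, out of at least $q^{d(d-1)/2}$ generators. For $k<d$, the size contains the additional factor $\gb dk$. When $k$ is much larger than $t$ and the theorem of~\cite{weiss} applies, its designs are therefore smaller than ours.

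\section{Conclusion}\label{sec:concl}

We have constructed explicit nontrivial simple $t$-designs for every strength, over every finite field and in every finite classical polar space of sufficiently large rank. This solves the construction problem left open in~\cite{flv}. Rank-metric syndromes make the coverage depend on a single integer, and a triangular moment system then equalizes its $t+1$ values.

The method has two limitations. It requires $k>2t$, so explicit designs with $t<k\le2t$ remain to be found for general $t$. Its index also grows exponentially with $n$, so it says nothing about explicit $q$-Steiner systems. Reducing the index would require sampling the marker subspaces $A$ as well as the maps $M$.

\end{document}
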